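# GOE statistics, delocalization and quantum diffusion for the Anderson model up to stretched-exponential scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model with Gaussian disorder of strength $\lambda$ on the torus $(\mathbb Z/L\mathbb Z)^d$, $d\ge2$. When $\lambda^{-2}\ll L\le\exp(\lambda^{-c})$, we prove that the eigenvalue process at every regular energy converges to $\mathrm{Sine}_1$, the bulk limit of the GOE. In the same range we prove a local law and sup-norm delocalization, at scales that are optimal up to logarithms. On $\mathbb Z^d$ we prove energy-resolved quantum diffusion, with the Boltzmann diffusion constant, up to times $\exp(\lambda^{-c})$.

## 1. Introduction

Let $d\ge 2$, $N=L^d$ and $\ell=\log N$. On $(\mathbb Z/L\mathbb Z)^d$ consider
$$H=\Delta+\lambda V,$$
where $\Delta$ is the adjacency matrix and $V$ is diagonal with independent standard Gaussian entries. The symbol of $\Delta$ is $\varepsilon(k)=2\sum_j\cos k_j$. The *regular energies* are
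$$\mathcal E_d=(-2d,2d)\setminus\big(\{0\}\cup(2d+4\mathbb Z)\big).$$
For $E\in\mathcal E_d$, the free density of states and the mean square velocity are
$$\rho(E)=\frac1{(2\pi)^d}\int_{\varepsilon=E}\frac{1}{|\nabla\varepsilon|},\qquad \mathsf v^2(E)=\frac1{(2\pi)^d\rho(E)}\int_{\varepsilon=E}|\nabla\varepsilon| .$$

### Results

Fix a compact set $I\subset\mathcal E_d$. There are constants $c_0,\gamma>0$, depending only on $d$ and $I$, for which the following three theorems hold. The first two concern any limit in which
$$\lambda\to0,\qquad \lambda^2L\to\infty,\qquad L\le\exp(\lambda^{-c_0}).\tag{1.1}$$
Thus the system is larger than the mean free path $\lambda^{-2}$, and the disorder may be as large as a negative power of $\log L$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$, uniformly in the parameters.

**Theorem 1 (GOE statistics).** *Assume (1.1), and let $E_j$ be the eigenvalues of $H$. For every $E\in I$, the point process $\sum_j\delta_{N\rho(E)(E_j-E)}$ converges in distribution to the $\mathrm{Sine}_1$ process of unit intensity.*

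**Theorem 2 (local law and delocalization).** *Assume (1.1). Let $z=E+i\eta$ with $E\in I$ and $\ell^{201}/N\le\eta\le\lambda^2$. Let $\omega$ be the solution of $\omega=z+\lambda^2(\Delta-\omega)^{-1}_{00}$ in the upper half-plane. Then w.o.p.*
$$\max_{x,y}\big|(H-z)^{-1}_{xy}-(\Delta-\omega)^{-1}_{xy}\big|\le \ell^6\big((N\eta)^{-1/2}+\lambda^{\gamma}\big).$$
*Moreover, w.o.p. every normalized eigenvector with eigenvalue in $I$ satisfies $\|\psi\|_\infty^2\le\ell^{202}/N$.*

**Theorem 3 (diffusion).** *Let $H=\Delta+\lambda V$ act on $\ell^2(\mathbb Z^d)$. As $\lambda\to0$, uniformly for $E\in I$ and $\exp(-\lambda^{-c_0}/3)\le\eta\le\lambda^2$,*
$$\eta^2\,\mathbb E\sum_x|x|^2\big|(H-E-i\eta)^{-1}_{0x}\big|^2=(1+o(1))\,\frac{\pi\rho(E)\mathsf v^2(E)}{2\,(\eta+\pi\rho(E)\lambda^2)} .$$

By Plancherel's theorem,
$$2\eta\int_0^\infty e^{-2\eta t}|(e^{-itH})_{0x}|^2dt=\frac\eta\pi\int|(H-E-i\eta)^{-1}_{0x}|^2dE.$$
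So Theorem 3 says that an interval of regular energies contributes $\asymp\lambda^{-2}t$ to the time-averaged mean square displacement at time $t=1/\eta$.

### Previous results

*Eigenvalue statistics.* GOE statistics in the diffusive regime is a classical prediction [Ef]. Valkó and Virág [VV] proved convergence to $\mathrm{Sine}_1$ along certain sequences of $m\times n$ boxes with $1\ll m\ll n$. Sadel and Virág [SV] extended this to almost every energy. In both papers the aspect ratio is uncontrolled and $\lambda^2n\to0$, so the box is shorter than the mean free path.

Problems 1 and 2 of [VV] ask for polynomial aspect ratio, possibly $n=O(m)$, and for higher dimensions. For periodic boundary conditions and Gaussian noise, Theorem 1 gives cubes in every dimension $d\ge2$. To my knowledge it is the first proof of random matrix statistics for the lattice Anderson model in the diffusive regime.

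*Diffusion and localization length.* Erdős, Salmhofer and Yau [ESY] reached times $\lambda^{-2-\kappa}$ for a small $\kappa$ and $d\ge3$. Black, Drogin and Hernández [BDH] reached $\lambda^{-2-\kappa}$ for $\kappa<\kappa_d$ and all $d\ge2$, with $\kappa_2=2/13$ and $\kappa_3=2/9$. They also showed that most eigenfunctions are not localized below the length $\lambda^{-2-\kappa/2}$. See [Fu] for a block version. Theorems 2 and 3 replace these powers by $\exp(\lambda^{-c})$. In $d=2$ the localization length is conjectured to be $\exp(C\lambda^{-2})$, so the upper bound in (1.1) should be optimal there apart from the value of $c_0$.

*Fixed disorder.* Recent preprints of OpenAI give, for uniform potentials, an interval of absolutely continuous spectrum near the band edge for $d\ge3$ [O1], and pure point spectrum for $d=2$ [O2]. The estimates of [O1] are at scales far above the level spacing, and that paper does not treat eigenvalue statistics or diffusion. A third preprint [O3] gives GOE statistics for weak disorder on random regular graphs.

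*Other models.* Delocalization or universality is known for band matrices and orbital models, which have many random entries per row [YY, DYYY, TYY, LY].

The present paper does not treat fixed $\lambda$ in $d\ge3$, non-Gaussian potentials, or Dirichlet boundary conditions.

### Method

We switch on the potential as a Brownian motion and follow the resolvent $G$ along a characteristic, as in [vSW, YY]. We control three quantities:

- the fourth moments of the rows of $G$;
- the matrix $(G_{xy}^2)$;
- the inverse of the graph Laplacian with conductances $|G_{xy}|^2$.

The first is central to [BDH], and all three are used in the multiscale construction of [O1]. Section 3 shows that in continuous time, matrix martingale estimates close this system down to nearly the level spacing, including in $d=2$.

Section 5 proves that eigenfunctions with nearby energies have the joint fourth moments of independent Gaussian waves. It follows that the last small increment of the potential acts on these eigenfunctions as a GOE matrix plus a scalar. This is a form of the "noise explosion" of [VV]. Section 6 deduces Theorem 1 from it, using [LSY].

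### Notation

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_p$ for the $\ell^p$ norm, $u\cdot v=\sum u_xv_x$, and $\circ$ for the entrywise product. A vector also denotes the corresponding diagonal matrix. The projection onto vectors with sum zero is $\Pi$.

Constants $c,C$ depend only on $d$ and $I$. We choose $c_0$ last. Since $\ell\le d\lambda^{-c_0}$, we may assume any finite number of inequalities of the form $\ell^C\le\lambda^{-c}$.

## 2. The free resolvent

Fix a compact neighbourhood $I'\subset\mathcal E_d$ of $I$. For $\operatorname{Re}\omega\in I'$ and $\eta_0=\operatorname{Im}\omega>0$, put
$$M=(\Delta-\omega)^{-1},\qquad\theta=M_{00},\qquad\tau_0=\frac{\eta_0}{\operatorname{Im}\theta},\qquad s(q)=\tau_0\sum_x|M_{0x}|^2e^{iq\cdot x}.$$
Here $q$ ranges over the dual lattice, represented in $[-\pi,\pi)^d$. The Ward identity gives $s(0)=1$, so $s$ is the characteristic function of a symmetric probability measure. Our small parameter is
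$$\beta=\frac1{N\tau_0}\Big(1+\sum_{q\ne0}\frac{s(q)^2}{1-s(q)}\Big).$$

**Lemma 2.1.** *There is $\gamma\in(0,1)$ such that the following hold uniformly as $\eta_0\to0$ and $L\eta_0\to\infty$.*

(a) *$|\theta|\le C$, $\operatorname{Im}\theta=\pi\rho(\operatorname{Re}\omega)+o(1)$, and $|M_{xy}|\le C\ell$.*

(b) *$\tau_0\|M\circ M\|=o(1)$.*

(c) *$s(q)<1$ for $q\neq0$, and $\beta\le C\ell^2\eta_0^{9\gamma}$.*

*Proof.* Write $E=\operatorname{Re}\omega$ and $\hat M(k)=(\varepsilon(k)-\omega)^{-1}$. Integrals over $k$ are normalized. Since $\rho$ is smooth and positive near $I'$,
$$\int|\hat M|^2\asymp\eta_0^{-1},\qquad\int|\hat M|\le C\ell,\qquad\Big|\int\hat M\Big|\le C.$$
Across a cell of the dual lattice, $\hat M$ changes by at most $C|\hat M|^2/L=o(|\hat M|)$. This proves (a), and lets us replace lattice averages by integrals below.

*A sublevel estimate.* Let $\phi(k)=\sum_j(\alpha_j\cos k_j+\alpha'_j\sin k_j)$. We claim that if $\phi$ vanishes on an open piece of $\{\varepsilon=E\}$, where $E\in\mathcal E_d$, then $\phi=0$.

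We may shrink the piece so that no $\sin k_j$ vanishes. Indeed, a piece on which $\sin k_j\equiv0$ would have normal $e_j$, although $\partial_j\varepsilon=0$ there. In the coordinates $c_j=\cos k_j$, the piece is then open in the hyperplane $\sum c_j=E/2$.

Given $i\ne j$, choose a point of the piece with $b=c_i+c_j\neq0$. For $d=2$ this is automatic, since $E\neq0$. Moving along the line $c_i=c$, $c_j=b-c$, we find that
$$(\alpha_i-\alpha_j)c\pm\alpha_i'\sqrt{1-c^2}\pm\alpha_j'\sqrt{1-(b-c)^2}$$
is constant. By analyticity this holds on the whole interval where both roots are positive. At one endpoint only the first root has unbounded derivative, and at the other only the second. Hence $\alpha_i'=\alpha_j'=0$ and $\alpha_i=\alpha_j$. So $\phi=\alpha_1E/2$ on the piece, which forces $\alpha_1=0$ and proves the claim.

Thus, at each point of each regular level surface, some tangential derivative of a nonzero $\phi$, possibly of order zero, is nonzero. This persists for nearby points, energies and $\phi$. Van der Corput's sublevel lemma [CCW] states that $|F^{(j)}|\ge1$ on an interval, $j\geq 1$, implies $|\{|F|\le h\}|\le C_jh^{1/j}$. By compactness,
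$$\operatorname{area}\{\varepsilon=E',\ |\phi|\le h\}\le Ch^c\tag{2.1}$$
for all $E'$ near $I'$ and all $\phi$ with unit coefficient vector.

*Two denominators.* We claim that for $|q|\ge\eta_0$,
$$\eta_0\int|\hat M(k)\hat M(k+q)|\,dk\le C(\eta_0/|q|)^c.\tag{2.2}$$
Let $b=(\eta_0|q|)^{1/2}$. By Cauchy–Schwarz, the region where $|\varepsilon(k)-E|\ge b$ or $|\varepsilon(k+q)-E|\ge b$ contributes at most $C(\eta_0/b)^{1/2}$. On the remaining region, $\phi(k)=\varepsilon(k+q)-\varepsilon(k)$ is at most $2b$ in modulus. This $\phi$ has the form above, with coefficient vector of length $\asymp|q|$. So (2.1), the coarea formula and Cauchy–Schwarz bound the remaining contribution by $C(b/|q|)^c$. This proves (2.2).

*Proof of (b).* The eigenvalues of $M\circ M$ are the lattice averages of $\hat M(k)\hat M(k+q)$. By (2.2) it suffices to treat bounded $|q|/\eta_0$. Substitute $\varepsilon(k)=E+\eta_0u$. By dominated convergence, $\eta_0\int\hat M(k)\hat M(k+q)\,dk$ differs by $o(1)$ from
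$$\frac1{(2\pi)^d}\int_{\varepsilon=E}\frac1{|\nabla\varepsilon|}\int_{\mathbb R}\frac{du}{(u-i)(u+q\cdot\nabla\varepsilon/\eta_0-i)}.$$
The inner integral vanishes, since both poles lie in the upper half-plane.

*Proof of (c).* The number $s(q)/\tau_0$ is the lattice average of $\hat M(k+q)\overline{\hat M(k)}$. Hence $N^{-1}\sum_q|s(q)|\le C\tau_0\ell^2$. Let $q_0=\eta_0^{3/4}$. For $|q|\ge q_0$, (2.2) gives $|s(q)|\le C\eta_0^{c}\le\frac12$. These $q$ contribute at most $C\ell^2\eta_0^c$ to $\beta$.

For $0<|q|<q_0$, apply $1-s(jq)\le j^2(1-s(q))$ with $j=\lceil q_0/|q|\rceil$. This gives $1-s(q)\ge|q|^2/(8q_0^2)$. Since $d\ge2$, these $q$ contribute at most
$$C\eta_0^{-1}q_0^2N^{-1}\sum_{q\ne0}|q|^{-2}\le C\ell\eta_0^{1/2}.$$
Finally, $1/(N\tau_0)\le C\eta_0$. ∎

By Plancherel's theorem and the identity $\frac{s}{1-s}=s+\frac{s^2}{1-s}$,
$$\sum_x|M_{0x}|^4\le\frac{2\beta}{\tau_0},\qquad\frac1{\tau_0}\le N\beta,\qquad\frac{|s(q)|}{\tau_0(1-s(q))}\le N\beta\quad(q\neq0).\tag{2.3}$$

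## 3. The resolvent flow

Assume (1.1). Call $\omega$ *admissible* if $\operatorname{Re}\omega\in I'$, $\eta_0\ge\lambda^2\min_{I'}\rho$ and $\eta_0^\gamma\le\ell^{-101}$. Then Lemma 2.1 applies and $\beta\le\eta_0^{8\gamma}$. Fix an admissible $\omega$.

Let $B_x(t)$ be independent standard Brownian motions, and put
$$H_t=\Delta+B(t),\qquad z_t=\omega-t\theta,\qquad G=(H_t-z_t)^{-1},\qquad f_x=G_{xx}-\theta .$$
We use the time-dependent parameters
$$\tau=\tau_0-t,\qquad\eta=\operatorname{Im}z_t=\tau\operatorname{Im}\theta\asymp\tau,\qquad K=N\tau,\qquad\varphi=K^{-1/2}+\eta_0^\gamma,\qquad\Lambda=\ell^5\varphi .$$
We run until the time $T$ at which $K=\ell^{200}$. On $[0,T]$ we have $\beta\le\varphi^8$, $\varphi\le2\ell^{-100}$ and $\int dt/\tau\le\ell$.

The matrix $G$ is complex symmetric and starts at $M$. By Itô's formula,
$$dG=GfG\,dt-G\,dB\,G.\tag{3.1}$$
Put $S=G\circ\bar G$ and $R=G\circ G$. The Ward identity reads $\sum_yS_{xy}=r_x/\tau$, where $r_x=1+\operatorname{Im}f_x/\operatorname{Im}\theta$. Hence $\mathcal L=r/\tau-S$ is a graph Laplacian. For real $u$,
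$$u\cdot\mathcal Lu=\tfrac12\sum_{x,y}S_{xy}(u_x-u_y)^2=\tfrac12\|[u,G]\|_{\rm HS}^2 .$$

On the range of $\Pi$, let $\Theta=(\tau^2\mathcal L)^{-1}$, and let $\Theta^\circ$ be the Fourier multiplier
$$\Theta^\circ(q)=\frac1\tau+\frac{s(q)}{\tau_0(1-s(q))}\ \ge\ \frac1{2\tau}.$$
These agree at $t=0$. Separating the frequencies with $s(q)\le\ell^{-2}$ from the others gives, for every real vector $j$,
$$\Pi j\cdot(\tau\Theta^\circ-1)\Pi j\le2\ell^{-2}\|j\|^2+\ell^2\tau\beta\|j\|_1^2.\tag{3.2}$$

**Proposition 3.1.** *W.o.p., for all $t\le T$,*
$$\max_{x,y}|G_{xy}-M_{xy}|\le\Lambda,\qquad\tau\max_x\sum_y|G_{xy}|^4\le C\varphi^2,$$
$$\tau\|R\|\le\tfrac14(\tau/\tau_0)^{1/2}+C\ell^2\Lambda,\qquad\pm(\Theta-\Theta^\circ)\le C\ell^2\Lambda\,\Theta^\circ .$$

We use the following form of the matrix Freedman inequality; compare [Tr].

**Lemma 3.2.** *Let $\mathcal M_t=\sum_w\int_0^tZ_w\,dB_w$, where the $Z_w$ are adapted complex symmetric matrices of size at most $N$, possibly scalars. Suppose that*
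$$\sum_w\|Z_wu\|^2\le\psi_t^2\tau^{-1}\|u\|^2\quad\text{for all real }u.$$
*Suppose that $\psi_t$ is deterministic and nondecreasing, and grows by a bounded factor when $\tau$ is halved. Then w.o.p. $\|\mathcal M_t\|\le\ell^2\psi_t$ for all $t\le T$.*

*Proof.* By taking real and imaginary parts, we may assume $Z_w$ is real. For real symmetric $X$ and $Z$, diagonalizing $X$ shows that $\partial_h^2\operatorname{tr}e^{X+hZ}|_{h=0}\le\operatorname{tr}Z^2e^X$. Let $\sigma_t^2=\int_0^t\psi^2/\tau\le\ell\psi_t^2$. Then $e^{-\alpha^2\sigma_t^2/2}\operatorname{tr}e^{\alpha\mathcal M_t}$ is a supermartingale for every real $\alpha$. Therefore
$$\mathbb P\Big(\sup_{t'\le t}\|\mathcal M_{t'}\|\ge\ell\sigma_t\Big)\le2Ne^{-\ell^2/2}.\tag{3.3}$$
Take a union bound over the $O(\ell)$ dyadic values of $\tau$. ∎

*Proof of Proposition 3.1.* Stop the process when one of the following inequalities first becomes an equality:
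$$\max|G_{xy}-M_{xy}|\le\Lambda,\qquad\tau\max_x\sum_y|G_{xy}|^4\le\ell\varphi^2,\qquad\tau\|R\|\le\tfrac12,$$
$$\|(\Theta^\circ)^{-1/2}\Theta(\Theta^\circ)^{-1/2}-1\|\le\ell^{-2}.$$
All four are strict at $t=0$. We show that w.o.p. they remain strict up to and including the stopping time, so the process never stops. All martingales below are stopped.

**Step 0: consequences of the stopping rule.** We have $r_x=1+O(\Lambda)$, so
$$\|Ge_x\|^2\le C/\tau,\qquad\|G\|\le C/\tau,\qquad\|Gv\|_4^2\le\|Gv\|\,\|Gv\|_\infty\le C\tau^{-3/2}\|v\|^2 .$$
Now use $|G_{xw}|^2\le2\Lambda^2+2|M_{xw}|^2$, Cauchy–Schwarz and (2.3). For every $x$ and $v$ this gives
$$\sum_w|G_{xw}|^2|(Gv)_w|^2\le2\Lambda^2\|Gv\|^2+C\sqrt\beta\,\tau^{-2}\|v\|^2\le C\Lambda^2\tau^{-2}\|v\|^2.\tag{3.4}$$

**Step 1: the matrix $R$.** By (3.1),
$$dR=(R^2+\mathcal R)\,dt+\sum_wA_w\,dB_w,\qquad\mathcal R=2G\circ(GfG),\qquad(A_w)_{xy}=-2G_{xy}G_{xw}G_{wy}.$$
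By Cauchy–Schwarz, the absolute row sums of the symmetric matrix $\mathcal R$ are at most $C\Lambda\tau^{-2}$. The same bound therefore holds for $\|\mathcal R\|$. Since $(A_wu)_x=-2G_{xw}(GuGe_x)_w$, (3.4) gives
$$\sum_w|(A_wu)_x|^2\le C\Lambda^2\tau^{-2}\|uGe_x\|^2.\tag{3.5}$$
Summing over $x$ gives $\sum_w\|A_wu\|^2\le C\Lambda^2\tau^{-3}\|u\|^2$. By Lemma 3.2,
$$\|R_t\|\le\frac1{4\tau_0}+\frac{C\ell^2\Lambda}\tau+\int_0^t\frac{\|R\|}{2\tau}\,dt' .$$
Gronwall's inequality gives the asserted bound on $R$, which is less than $\frac12$.

**Step 2: the Laplacian.** We have
$$dS_{xy}=\big[(S^2)_{xy}+2\operatorname{Re}\bar G_{xy}(GfG)_{xy}\big]dt-2\sum_w\operatorname{Re}(\bar G_{xy}G_{xw}G_{wy})\,dB_w .$$
Fix a real $u$ and let $X=[u,G]$. Writing $u_x-u_y=(u_x-u_w)-(u_y-u_w)$, we obtain
$$\tfrac12\sum_{x,y}(S^2)_{xy}(u_x-u_y)^2=\frac1\tau\sum_{x,w}r_wS_{xw}(u_x-u_w)^2-\|\mathcal Lu\|^2 .$$
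Since $u$ commutes with $f$, the other drift term of $u\cdot\mathcal Lu$ is
$$\operatorname{Re}\operatorname{tr}X^*(XfG+GfX)=O(\Lambda/\tau)\|X\|_{\rm HS}^2.$$
Therefore
$$d\mathcal L=\Big(\frac2\tau\mathcal L-\mathcal L^2+\mathcal E\Big)dt+\sum_wZ_w\,dB_w,\qquad\pm\mathcal E\le\frac{C\Lambda}\tau\mathcal L,$$
where $(Z_wu)_x=-2\operatorname{Re}[G_{xw}(\bar XG)_{xw}]$. All these matrices are real symmetric and annihilate constants.

Applying (3.4) to the rows of $\bar X$, and then Cauchy–Schwarz in $x$, gives respectively
$$\sum_w\|Z_wu\|^2\le C\Lambda^2\tau^{-2}\|X\|_{\rm HS}^2,\qquad\sum_w\|Z_wu\|_1^2\le C\tau^{-1}\|\bar XG\|_{\rm HS}^2\le C\tau^{-3}\|X\|_{\rm HS}^2 .$$
Since $\mathcal L^{-1}\le2\tau^2\Theta^\circ$, (3.2) yields
$$\sum_wZ_w\mathcal L^{-1}Z_w\le C(\Lambda^2+\ell^2\beta)\tau^{-1}\mathcal L .$$
Put $\tilde Z_w=\mathcal L^{-1/2}Z_w\mathcal L^{-1/2}$ and $\tilde{\mathcal E}=\mathcal L^{-1/2}\mathcal E\mathcal L^{-1/2}$. Then $\|\sum\tilde Z_w^2\|\le C\Lambda^2/\tau$ and $\|\tilde{\mathcal E}\|\le C\Lambda/\tau$. Itô's formula for the inverse gives
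$$d(\Theta-\Theta^\circ)=\Theta^{1/2}\Big[\Big(\sum_w\tilde Z_w^2-\tilde{\mathcal E}\Big)dt-\sum_w\tilde Z_w\,dB_w\Big]\Theta^{1/2}.$$

Fix a deterministic $t'\le T$ and conjugate by $(\Theta^\circ_{t'})^{-1/2}$. Because $\Theta^\circ$ increases with time, $\Theta_t\le2\Theta^\circ_{t'}$ for $t\le t'$. Lemma 3.2 therefore gives
$$\pm(\Theta_t-\Theta_t^\circ)\le C\ell^2\Lambda_{t'}\Theta^\circ_{t'}\qquad(t\le t').$$
If $\tau_t\le2\tau_{t'}$, then $\Theta^\circ_{t'}\le3\Theta^\circ_t$. A union bound over dyadic values of $\tau_{t'}$ proves the asserted bound on $\Theta$.

**Step 3: fourth moments.** Fix $x$. Let $g=Ge_x$, $j_y=|g_y|^2$, $v_y=|g_y|^2\bar g_y$ and $Y=\|g\|_4^4$. By (3.1), the drift of $Y$ is at most
$$6\,j\cdot Sj+4Y^{3/4}\|Gfg\|_4,$$
and its martingale part is $-4\operatorname{Re}\sum_wg_w(Gv)_w\,dB_w$.

On the range of $\Pi$ we have
$$\tau\mathcal L\ge(\tau\Theta^\circ)^{-1}-2\ell^{-2}\ge1-(\tau\Theta^\circ-1)-2\ell^{-2}.$$
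Using $\tau S=r-\tau\mathcal L$, (3.2) and $\|j\|_1\le C/\tau$, we get
$$\tau\,j\cdot Sj\le C\ell^{-2}Y+C(N^{-1}+\ell^2\tau\beta)\tau^{-2}\le C\varphi^2/\tau .$$
Also $Y^{3/4}\|Gfg\|_4\le C(\ell\varphi^2/\tau)^{3/4}\Lambda\tau^{-5/4}\le\varphi^2\tau^{-2}$. So the integrated drift is at most $C\varphi^2/\tau$.

Splitting the sum according to whether $|M_{xy}|\le\Lambda$ gives
$$\|v\|^2\le4\Lambda^2Y+C\ell^2\beta/\tau_0\le C\ell^{11}\varphi^4/\tau.$$
By (3.4), the martingale has quadratic variation rate at most $C\ell^{21}\varphi^6\tau^{-3}$. By Lemma 3.2 it is at most $\ell^{13}\varphi^3/\tau$. Hence $\tau Y\le C\varphi^2$.

**Step 4: the entries.** The diagonal of (3.1) is $df=Rf\,dt-R\,dB$. We remove the linear drift by passing to
$$h=\Gamma f,\qquad\Gamma=(1-\tau R)^{-1}.$$
The absolute row sums of $\tau R$ are $r_x$. As in [EKYY], this gives
$$\|\Gamma\|_{\infty\to\infty}\le\sum_{k\ge0}\min\big((1+C\Lambda)^k,\sqrt N2^{-k}\big)\le C\ell .$$
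In particular $\|h\|_\infty\le C\ell\Lambda$.

Write $dh=\mu\,dt+\sum_wb_w\,dB_w$ and differentiate $(1-\tau R)h=f$. Since $(\tau R^2-R)h=-Rf$, the linear drift cancels, and
$$b_w=\Gamma(\tau A_wh-Re_w),\qquad\mu=\tau\Gamma\Big(\mathcal Rh+\sum_wA_wb_w\Big).$$
By (3.5) and the stopping rule,
$$\max_x\sum_w|b_w(x)|^2\le C\ell^2(\ell^2\Lambda^4+\ell\varphi^2)/\tau\le C\ell^3\varphi^2/\tau .$$
Consequently
$$\Big|\sum_w(A_wb_w)_x\Big|\le2\Big(\sum_{y,w}|G_{xy}|^2|b_w(y)|^2\Big)^{1/2}\Big(\sum_{y,w}|G_{xw}|^2|G_{wy}|^2\Big)^{1/2}\le C\ell^{3/2}\varphi\tau^{-2}.$$
So $\|\mu\|_\infty\le C\ell^{5/2}\varphi/\tau$. Since $h=0$ initially, Lemma 3.2 gives $\|f\|_\infty\le3\|h\|_\infty\le C\ell^{7/2}\varphi$.

Return to (3.1). The drift of $G_{xy}$ is at most $C\|f\|_\infty/\tau$. Its quadratic variation rate is $\sum_w|G_{xw}G_{wy}|^2\le\ell\varphi^2/\tau$. Hence $|G_{xy}-M_{xy}|\le C\ell^{9/2}\varphi<\Lambda$. ∎

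Near the level spacing we need a sharper bound on vectors with sum zero.

**Proposition 3.3.** *W.o.p., for all $t\le T$ with $K\le\eta_0^{-\gamma}$ and all $u$ with sum zero,*
$$\|GuG\|_{\rm HS}^2\le C\ell^{20}N^{-1}\tau^{-4}\|u\|^2 .$$

*Proof.* It suffices to treat real $u$. Let $J=\operatorname{Im}G\circ\operatorname{Im}G=\frac12(S-\operatorname{Re}R)$. Then
$$u\cdot Ju=\operatorname{tr}(u\operatorname{Im}G\,u\operatorname{Im}G)=\eta^2\|GuG\|_{\rm HS}^2.$$
Put $K_*=\eta_0^{-2\gamma}$ and consider the times with $K\le K_*$. At these times $\varphi\le2K^{-1/2}$ and $\beta\le K^{-4}$. We have $\tau S\Pi=(r-1)\Pi+(1-(\tau\Theta)^{-1})\Pi$, so Proposition 3.1 and (2.3) give
$$\|S\Pi\|+\|R\|\le C\ell^7K^{-1/2}/\tau.\tag{3.6}$$

Let $\chi=N(K^{-2}+K_*^{-3/2})$. By (3.6), $\|\Pi J\Pi\|\le C\ell^7\chi$ when $K=K_*$. Starting from that time, add the stopping condition $\|\Pi J\Pi\|\le\ell^{20}\chi$. We have
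$$dJ=\big[\tfrac12(S^2-\operatorname{Re}R^2)+2\operatorname{Im}G\circ\operatorname{Im}(GfG)\big]dt+\sum_wZ'_w\,dB_w,$$
where $(Z_w'u)_x=-2\operatorname{Im}[G_{xw}(Gu\operatorname{Im}G\,e_x)_w]$.

Cauchy–Schwarz gives $|\operatorname{tr}(u\operatorname{Im}G\,uGfG)|\le\|f\|_\infty\eta^{-1}\,u\cdot Ju$. Together with (3.6), this bounds the norm of the drift of $\Pi J\Pi$ by $C\ell^{14}\chi/\tau$. The first inequality in (3.4) gives, for $u=\Pi u$,
$$\sum_w\|Z_w'u\|^2\le C\Lambda^2\tau^{-2}\,u\cdot Ju+C\sqrt\beta\,\tau^{-3}\|u\|^2\le C\ell^{30}\chi^2\tau^{-1}\|u\|^2 .$$
By Lemma 3.2, $\|\Pi J\Pi\|\le C\ell^{17}\chi$, so w.o.p. the process does not stop. Finally, $\chi\le2NK^{-2}$ when $K\le K_*^{1/2}$. ∎

## 4. Proofs of Theorems 2 and 3

Fix $t\in[\lambda^2/2,\lambda^2]$. Let $z=E+i\eta$ with
$$\operatorname{dist}(E,I)\le\lambda,\qquad\ell^{201}/N\le\eta\le\ell^{-102/\gamma}.$$
By Lemma 2.1(a), the map $\omega\mapsto z+t\theta(\omega)$ preserves the compact convex set
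$$\{|\omega-z|\le C\lambda^2,\ \operatorname{Im}\omega\ge\eta+\lambda^2\min\nolimits_{I'}\rho\}.$$
So it has a fixed point. This point is admissible and satisfies $z_t=z$, $\eta_0\asymp\eta+\lambda^2$ and $t\le T$.

The fixed point is unique in the upper half-plane. Indeed, every fixed point satisfies $tN^{-1}\|M\|_{\rm HS}^2<1$. Two distinct ones would satisfy $tN^{-1}\operatorname{tr}M_1M_2=1$, contradicting Cauchy–Schwarz.

Write $G(z)=(H_t-z)^{-1}$. Apply Proposition 3.1 on a polynomially fine grid of $z$. W.o.p., simultaneously for all $z$ as above and all $x,y$,
$$|G_{xx}(z)|\le C,\qquad\operatorname{Im}G_{xx}(z)=\pi\rho(E)+o(1),\tag{4.1}$$
$$|G_{xx}(z)-G_{yy}(z)|\le C\ell^5\big((N\eta)^{-1/2}+(\eta+\lambda^2)^\gamma\big).\tag{4.2}$$

*Proof of Theorem 2.* The matrix $H_{\lambda^2}$ has the law of $H$, so the local law follows from Proposition 3.1. If $H\psi=E\psi$, then $|\psi(x)|^2\le\eta\operatorname{Im}G_{xx}(E+i\eta)$. Take $\eta=\ell^{201}/N$ and use (4.1). ∎

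*Proof of Theorem 3.* Take $L=\lceil\eta^{-2}\rceil$, which satisfies (1.1), and take $t=\lambda^2$ and $q=2\pi e_1/L$. Test the bound on $\Theta$ in Proposition 3.1 on the vector $e^{iq\cdot x}$, and take expectations. By translation invariance, on the torus,
$$\mathbb E\sum_x|G_{0x}|^2(1-\cos q\cdot x)=(1+o(1))\frac{\tau_0(1-s(q))}{\tau\,[\tau s(q)+\tau_0(1-s(q))]}.\tag{4.3}$$
The exceptional event is negligible, since $\|G\|\le1/\eta$ and the right side is at least a power of $\eta$.

The Combes–Thomas bound [AW] states that $|G_{xy}|\le C\eta^{-1}e^{-c\eta|x-y|}$ for every real potential, on the torus and on $\mathbb Z^d$. So, up to errors smaller than any power of $\eta$, we may restrict all sums to $|x|\le\eta^{-3/2}$. By the resolvent identity we may also replace the torus resolvents $G$ and $M$ by their versions on $\mathbb Z^d$. In this range $1-\cos q\cdot x=(\frac12+o(1))|q|^2x_1^2$.

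On $\mathbb Z^d$,
$$\sum_x|x|^2|M_{0x}|^2=\int\frac{|\nabla\varepsilon|^2}{|\varepsilon-\omega|^4}\,dk=(1+o(1))\frac{\pi\rho(E)\mathsf v^2(E)}{2\eta_0^3}.$$
In particular $\tau_0(1-s(q))\asymp\eta^4/\eta_0=o(\tau)$. So (4.3) and lattice symmetry give
$$\mathbb E\sum_x|x|^2|G_{0x}|^2=(1+o(1))(\tau_0/\tau)^2\sum_x|x|^2|M_{0x}|^2 .$$
Finally, $\tau_0/\tau=\eta_0/\eta$ and $\eta_0=\eta+(\pi\rho(E)+o(1))\lambda^2$. ∎

## 5. Gaussian fourth moments of eigenfunctions

Fix $E\in I$ and put
$$n=\lambda^{-\gamma/100},\qquad\delta=n^{1/10}/N,\qquad t_1=\lambda^2-\delta,\qquad\kappa=\ell^{21}.$$
By the choice of $c_0$, every fixed power of $\ell$ appearing below is at most $n^{1/100}$.

Let $(E_i,\psi_i)$ be the eigenvalues and real orthonormal eigenvectors of $H_{t_1}$. Define
$$W_{ijkl}=N\sum_x\psi_i(x)\psi_j(x)\psi_k(x)\psi_l(x)-\delta_{ij}\delta_{kl}-\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}.$$

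**Proposition 5.1.** *We have $\mathbb E\sum W_{ijkl}^2\le n^{-2}$, where the sum runs over all quadruples of eigenvalues within distance $2n/N$ of $E$.*

*Proof.* Let $\nu$ be the signed measure on $\mathbb R^N$ given by $N^{-1}\sum_x\delta_{e_x}$ minus the Gaussian law $\mathcal N(0,N^{-1}\mathrm{Id})$. The numbers $W_{ijkl}$ are the coordinates, in the eigenbasis, of the deterministic tensor $W=N^2\int v^{\otimes4}d\nu(v)$. We follow $W$ and its partial traces, weighted by resolvents, along the flow.

**Step 1: setup.** Use the flow of Section 3 with $z_{t_1}=E+in/N$. Let $t_0$ be the time when $K=n^{20}$. On $[t_0,t_1]$ we have $\Lambda\le C\ell^5K^{-1/2}$.

For real $v$, put $G^+=G$, $G^-=\bar G$ and $a^\pm(v)=\sqrt\tau\,G^\pm v$. For $\sigma\in\{+,-\}^4$ define
$$U_0^\sigma=\int a^{\sigma_1}\otimes a^{\sigma_2}\otimes a^{\sigma_3}\otimes a^{\sigma_4}\,d\nu .$$
Let $U_1^\sigma$ be the matrix obtained by contracting the first two indices, and let $U_2^\sigma=\operatorname{tr}U_1^\sigma$. For $m=0,1,2$ put
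$$\alpha_m^2=\sum_\sigma\|U_m^\sigma\|_{\rm HS}^2,\qquad D_m=K^{2-m}\alpha_m^2 .$$
Expanding in the eigenbasis at time $t_1$ gives $\sum W_{ijkl}^2\le Cn^2D_0$. So it suffices to prove
$$\mathbb ED_0(t_1)\le C\kappa^3n^{-5}.\tag{5.1}$$

Write $\mathsf k=a^-(v)\cdot a^+(v')$, $p=a^{\sigma_1}\cdot a^{\sigma_2}$ and $\tilde p=a^{\sigma_3}\cdot a^{\sigma_4}$. The squared norms of $U_0^\sigma,U_1^\sigma,U_2^\sigma$ are the integrals against $d\nu(v)d\nu(v')$ of
$$\mathsf k^4,\qquad p(v)\overline{p(v')}\,\mathsf k^2,\qquad p(v)\tilde p(v)\overline{p(v')\tilde p(v')}.\tag{5.2}$$

For signs $\sigma,\sigma'$ let $a=a^\sigma(v)$ and $a'=a^{\sigma'}(v')$. With $f^+=f$ and $f^-=\bar f$, (3.1) gives
$$d(a\cdot a')=a\cdot\mathsf Ma'\,dt-\sum_w\big[a_w(G^\sigma a')_w+a'_w(G^{\sigma'}a)_w\big]dB_w,\tag{5.3}$$
$$\mathsf M=-\tau^{-1}+\operatorname{diag}(G^\sigma G^{\sigma'})+f^\sigma G^\sigma+G^{\sigma'}f^{\sigma'}.$$
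Since $\mathsf k=\operatorname{Im}(v\cdot Gv')/\operatorname{Im}\theta$, the formula for $d\mathsf k$ can also be written as
$$d\mathsf k=\eta^{-1}\operatorname{Im}\sum_wa^+_w(v)a_w^+(v')(f_w\,dt-dB_w).\tag{5.4}$$

**Step 2: spectral cutoff.** Let $P'$ be the spectral projection of $H_t$ onto $[E-n^{140}/N,E+n^{140}/N]$. Consider a second flow, ending at $E+in^{140}/N$ at time $t_1$. During $[t_0,t_1]$ its spectral parameter moves by only $O(n^{20}/N)$. Also $n^{140}=\lambda^{-1.4\gamma}\ll\eta_0^{-\gamma}$. Propositions 3.1 and 3.3 for this second flow give, w.o.p. on $[t_0,t_1]$,
$$\|(1-P')a^\pm(e_x)\|\le Cn^{-60},\qquad\|P'uP'\|_{\rm HS}^2\le\frac\kappa N\|u\|^2\quad(u=\Pi u).\tag{5.5}$$
By duality, every matrix $X=P'XP'$ satisfies
$$\|\Pi\operatorname{diag}X\|^2\le\frac\kappa N\|X\|_{\rm HS}^2,\qquad\sum_w|X_{ww}|^2\le\frac{|\operatorname{tr}X|^2+\kappa\|X\|_{\rm HS}^2}N.\tag{5.6}$$

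Gaussian moments are comparable to second moments. Hence the $L^4(|\nu|)$ norms of $\|a^\pm\|$ and $\|(1-P')a^\pm\|$ are $O(1)$ and $O(n^{-60})$ respectively.

In (5.3) we have $\|\mathsf M\|\le C/\tau$, and the vector of noise coefficients has norm at most $C\tau^{-1/2}\|a\|\|a'\|$. So each product in (5.2), and $\tau$ times its drift, is a finite sum of multilinear forms of bounded norm in eight vectors $a^\pm$. Replacing $v,v'$ by $P'v,P'v'$ in these expressions therefore changes $D_m$, and $\tau$ times its drift, by $O(K^2n^{-60})=O(n^{-20})$.

We make this replacement throughout Steps 3 and 4. It is made after applying Itô's formula, so $P'$ is never differentiated.

**Step 3: a priori bounds.** As a bilinear form on matrices,
$$W(X,Y)=N\,\Pi\operatorname{diag}X\cdot\Pi\operatorname{diag}Y-\operatorname{tr}XY-\operatorname{tr}XY^T.$$
By (5.6), its restriction to matrices $X=P'XP'$ has norm at most $\kappa+2$. We also have $\|G\|\le C/\tau$, $\|G\|_{\rm HS}^2\le CN/\tau$ and $\|G^2\|_{\rm HS}^2\le CN/\tau^3$. Therefore
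$$\alpha_0\le\frac{C\kappa\tau^2}{N^2}\|G\|^2\|G\|_{\rm HS}^2\le\frac{C\kappa}K,\qquad\alpha_1\le\frac{C\kappa\tau^2}{N^2}\|G\|^2\|G^2\|_{\rm HS}\le\frac{C\kappa}{K^{3/2}},$$
$$\alpha_2\le\frac{C\kappa\tau^2}{N^2}\|G^2\|_{\rm HS}^2\le\frac{C\kappa}K.$$
For the original quantities this gives
$$D_0\le C\kappa^2,\qquad D_1+D_2\le C\kappa^2K^{-2}+Cn^{-20}.\tag{5.7}$$

**Step 4: the drifts.** Apply Itô's product rule to (5.2). In each resulting term, the integrals over $v$ and $v'$ factor, and we use Cauchy–Schwarz. We list upper bounds, up to constants, for all contributions to $\tau$ times the drift of $\alpha_m^2$. Signs are suppressed. We use that permuting the indices of $U_0^\sigma$ only permutes $\sigma$.

1. *Drift of $\mathsf k$.* By (5.4), this inserts $f/\eta$ into one index. It contributes $\Lambda\alpha_m^2$ for $m=0,1$.

2. *Drift of $p$ or $\tilde p$.* Write $P'\mathsf MP'=\mu P'+\mathsf M'$ with $\mu=-\tau^{-1}+N^{-1}\operatorname{tr}G^\sigma G^{\sigma'}$. The Ward identity gives $\operatorname{Re}\mu\le C\Lambda/\tau$. By (5.5),
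$$\|\mathsf M'\|_{\rm HS}\le C(\sqrt\kappa+\Lambda\sqrt K)/\tau\le C\sqrt\kappa/\tau.$$
The scalar part adds $2\operatorname{Re}\mu\,\|U^\sigma_m\|_{\rm HS}^2$ to the drift. The total contribution is $\Lambda\alpha_m^2+\sqrt\kappa\,\alpha_{m-1}\alpha_m$ for $m=1,2$.

3. *Bracket of $\mathsf k$ with $\mathsf k$.* By (5.4), this gives $\tau\eta^{-2}\sum_{w,i,j}|(U_0)_{wwij}|^2$ for $m=0$, and $\tau\eta^{-2}\sum_w|(U_1)_{ww}|^2$ for $m=1$. By (5.6) it contributes $(\alpha_{m+1}^2+\kappa\alpha_m^2)/K$.

4. *Bracket of a factor $p$ or $\tilde p$ at $v$ with one at $v'$.* Use (5.3) and $\sum_w|(GX)_{ww}|^2\le C\tau^{-1}\|X\|_{\rm HS}^2$. The contribution is $\alpha_{m-1}^2$ for $m=1,2$.

5. *Bracket of $p$ with $\mathsf k$*, for $m=1$. By (5.6), the contribution is
$$\frac\tau\eta\Big|\sum_{w,i,j}G_{wi}(U_0)_{wwij}(U_1)_{wj}\Big|\le CK^{-1/2}(\alpha_1+\sqrt\kappa\,\alpha_0)\alpha_1 .$$

6. *Bracket of $p$ with $\tilde p$ at the same point*, for $m=2$. We have $\sum_w\|Ge_w\|^4\le CN\tau^{-2}$. So by (5.6) the contribution is
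$$\tau\alpha_2\Big|\sum_{w,i,j}G_{wi}G_{wj}(U_0)_{wwij}\Big|\le C(\alpha_1+\sqrt\kappa\,\alpha_0)\alpha_2 .$$

**Step 5: conclusion.** Let $d_m=\mathbb ED_m$, and let a dot denote $\tau\,d/dt$, the derivative with respect to $\log(1/K)$. The $D_m$ and their Itô coefficients are deterministically bounded by $N^C$, so exceptional events are negligible. Substitute $\alpha_m^2=K^{m-2}D_m$ in Step 4. With
$$\mathsf e=C\sqrt{\kappa/K}\,(d_0+d_1+d_2)+Cn^{-20},$$
we obtain, for some constant $C_1\ge 1$,
$$\dot d_0\le-2d_0+C_1d_1+\mathsf e,\qquad\dot d_1\le-d_1+C_1d_2+\mathsf e,\qquad\dot d_2\le\mathsf e .$$

While $K\ge n^{10}$, (5.7) gives $\dot d_0\le-2d_0+C\kappa^3n^{-5}$. Hence $d_0+d_1+d_2\le C\kappa^3n^{-5}$ when $K=n^{10}$.

From then on, use $\Psi=d_0+C_1d_1+C_1^2d_2$, which satisfies
$$\dot\Psi\le C\sqrt{\kappa/K}\,\Psi+Cn^{-20}.$$
Since $\int^{t_1}\sqrt{\kappa/K}\,dt/\tau\le C\sqrt{\kappa/n}\le1$, Gronwall's inequality proves (5.1). ∎

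## 6. Proof of Theorem 1

We use the following special case of the theorem of Landon, Sosoe and Yau [LSY, Theorem 2.2]. Here $\mathrm{GOE}_m$ has entry variances $(1+\delta_{ij})/m$.

**Theorem (LSY).** *Let $D$ be a deterministic real diagonal $m\times m$ matrix with $\|D\|\le1$, and let $\mathfrak m(\zeta)=m^{-1}\operatorname{tr}(D-\zeta)^{-1}$. Suppose that $\operatorname{Im}\mathfrak m(\zeta)\asymp1$ for $|\operatorname{Re}\zeta|\le m^{-1/4}$ and $m^{-19/20}\le\operatorname{Im}\zeta\le10$. Let $\mathsf t\asymp m^{-9/10}$ and $|e|\le\frac12m^{-1/4}$. Let $\rho_{\rm fc}$ be the density whose Stieltjes transform solves $\mathfrak m_{\rm fc}(\zeta)=\mathfrak m(\zeta+\mathsf t\,\mathfrak m_{\rm fc}(\zeta))$. Centre the eigenvalues of $D+\sqrt{\mathsf t}\,\mathrm{GOE}_m$ at $e$ and multiply them by $m\rho_{\rm fc}(e)$. Then, as $m\to\infty$, their correlation functions converge vaguely to those of $\mathrm{Sine}_1$.*

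Since $\mathrm{Sine}_1$ is determined by its correlation functions, this gives convergence in distribution. It holds along every sequence satisfying the hypotheses, so we may apply it conditionally.

Write $H=H^0+\mathcal V$, where $H^0=H_{t_1}$ and $\mathcal V=\sqrt\delta\,V$, with $V$ now a standard Gaussian potential independent of $H^0$. Condition on $H^0$. With probability tending to one, it satisfies (4.1), (4.2) and $\sum W_{ijkl}^2\le1/n$. We assume these bounds. From now on $G(z)=(H^0-z)^{-1}$, and $X\prec Y$ means $|X|\le\ell^CY$.

**Step 1: a spectral window.** By (4.1), at most $Cn$ eigenvalues of $H^0$ lie within $3n/N$ of $E$. So we can choose $a\in[n/N,2n/N]$ such that $E\pm a$ are at distance at least $c/N$ from the spectrum. Let $P$ be the spectral projection of $H^0$ onto $[E-a,E+a]$, and let $m\le Cn$ be its rank. Put
$$Q=1-P,\qquad G_Q=Q(H^0-E)^{-1},\qquad\varsigma=(G_Q)_{00},$$
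$$z_*=E+in^{1/5}/N,\qquad F=|H^0-z_*|^{-1/2}.$$
We claim that
$$\operatorname{tr}G_Q^2\le CN/a,\qquad(F^2)_{xx}\prec1,\qquad\varsigma\prec1,\qquad(G_Q)_{xx}-\varsigma\prec n^{-1/2}.\tag{6.1}$$

The first bound follows from (4.1) at $E+ia$. For the second, use
$$(F^2)_{xx}\le C\int_{\operatorname{Im}z_*}^\infty\operatorname{Im}G_{xx}(E+iy)\,\frac{dy}y,$$
with (4.1) for $y\le\ell^{-102/\gamma}$ and $\operatorname{Im}G_{xx}\le1/y$ for larger $y$. The third follows from $|G_Q|\le2F^2$.

For the fourth, note that $G_Q$ is the average of $G(\zeta)$ over the circle $|\zeta-E|=a$. By (4.2), the arcs with $|\operatorname{Im}\zeta|\ge\ell^{201}/N$ contribute $\prec n^{-1/2}$ to $(G_Q)_{xx}-(G_Q)_{00}$. The remaining arcs form a fraction $\prec1/n$ of the circle. On them, let $\zeta'=\operatorname{Re}\zeta+i\ell^{201}/N$. Since $\zeta$ is at distance at least $c/N$ from the spectrum, the spectral decomposition gives $G_{xx}(\zeta)-G_{xx}(\zeta')\prec\operatorname{Im}G_{xx}(\zeta')$. So $G_{xx}(\zeta)\prec1$ there, and (6.1) follows.

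**Step 2: the compressed matrix has $\mathrm{Sine}_1$ statistics.** On the range of $P$, let
$$X=PHP-\delta\varsigma.$$
In the eigenbasis of $H^0$, the Gaussian matrix $\sqrt N\,PVP$ has covariance
$$\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}+W_{ijkl}.$$
Without $W$, this is the covariance of $\sqrt m\,\mathrm{GOE}_m+\xi\,\mathrm{Id}$, where $\xi$ is an independent standard Gaussian. That covariance is at least $2$ as an operator on symmetric matrices. So the relative entropy of the two Gaussian laws is at most $C\sum W_{ijkl}^2=o(1)$. By Pinsker's inequality they can be coupled to agree with probability $1-o(1)$. On that event,
$$\frac{X-E}a=D+\sqrt{\mathsf t}\,\mathrm{GOE}_m-e,$$
where
$$D=\frac{PH^0P-E}a,\qquad\mathsf t=\frac{\delta m}{Na^2},\qquad e=\frac{\delta\varsigma-\xi\sqrt{\delta/N}}a .$$
With probability $1-o(1)$ we have $|e|\le n^{-1/2}$.

Let $|\operatorname{Re}\zeta|\le\frac12$ and $n^{-0.96}\le\operatorname{Im}\zeta\le1$. By (6.1), $\operatorname{Im}\operatorname{tr}QG(E+a\zeta)\le CN\operatorname{Im}\zeta$. With (4.1), this gives
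$$\operatorname{Im}\operatorname{tr}(D-\zeta)^{-1}=aN\big(\pi\rho(E)+o(1)+O(\operatorname{Im}\zeta)\big).\tag{6.2}$$
Taking $\zeta=ic$ with $c$ small shows that $m\asymp n$. Hence $\mathsf t\asymp m^{-9/10}$. The hypothesis on $\mathfrak m$ follows from (6.2) when $\operatorname{Im}\zeta\le c$, and from $\|D\|\le1$ otherwise.

It remains to identify $\rho_{\rm fc}(e)$. Let $\zeta_1=e+\mathsf t\,\mathfrak m_{\rm fc}(e+i0)$. The imaginary part of the defining equation gives
$$m^{-1}\operatorname{tr}|D-\zeta_1|^{-2}\le1/\mathsf t.$$
By Cauchy–Schwarz, $|\mathfrak m_{\rm fc}|\le\mathsf t^{-1/2}$, so $\zeta_1=o(1)$. Also $\operatorname{Im}\zeta_1\ge m^{-19/20}$, since otherwise (6.2) would make the left side at least $cm^{19/20}\gg1/\mathsf t$. Now (6.2) at $\zeta_1$ gives $m\rho_{\rm fc}(e)=aN\rho(E)(1+o(1))$.

By the theorem of [LSY], the eigenvalues of $N\rho(E)(X-E)$ converge to $\mathrm{Sine}_1$.

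**Step 3: $H$ and $X$ have the same local eigenvalue counts.** Fix a real $u$ and put $E'=E+u/(N\rho(E))$. Write $F_P=FP$ and $F_Q=FQ$.

The proof of (3.3) shows that $\|\sum_xV_xZ_x\|\le\ell\|\sum_xZ_x^2\|^{1/2}$ w.o.p., for deterministic real symmetric $Z_x$. With (6.1), this gives
$$\|F\mathcal VF\|\prec\sqrt\delta\,\|F\|\le n^{-1/20},\qquad\|F_Q\mathcal VF_Q\|\prec\sqrt\delta\,\|F_Q\|\le n^{-9/20}.$$
On the range of $Q$, the eigenvalues of $F_Q(H^0-E)F_Q$ have modulus in $[\frac12,1]$. Also $|E'-E|\,\|F_Q\|^2=O(1/n)$. Therefore $Q(H-E')Q$ is invertible on that range, and has as many negative eigenvalues as $Q(H^0-E)Q$. Moreover,
$$(Q(H-E')Q)^{-1}=G_Q+F_Q\mathcal KF_Q,\qquad\|\mathcal K\|\prec n^{-9/20}.$$

Let $\Sigma=P\mathcal VQ\,(Q(H-E')Q)^{-1}Q\mathcal VP$. Up to an error of norm $\prec n^{-9/20}$, the matrix $F_P\Sigma F_P$ equals
$$\delta\sum_{x,y}V_xV_y(G_Q)_{xy}(F_Pe_x)(F_Pe_y)^T .$$
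By (6.1), the mean of this sum differs from $\delta\varsigma F_P^2$ by $\prec n^{-1/2}$ in norm. Its variance in Hilbert–Schmidt norm is $\prec\delta^2\operatorname{tr}G_Q^2\le Cn^{-4/5}$. Thus, with probability $1-o(1)$,
$$\|F_P(\Sigma-\delta\varsigma)F_P\|\le n^{-1/3}.\tag{6.3}$$

Next, on the range of $P$, the matrix $F_P(H^0-z_*)F_P$ is unitary, and $F_P(X-z_*)F_P$ differs from it by $o(1)$. So $g=(X-z_*)^{-1}$ has the form $F_P\mathcal YF_P$ with $\|\mathcal Y\|\le2$. Fix $\epsilon\in(0,1)$ and suppose that $\operatorname{dist}(E',\operatorname{spec}X)\ge\epsilon/N$. The identity
$$(X-E')^{-1}=g+(E'-z_*)g^2+(E'-z_*)^2g(X-E')^{-1}g$$
then gives
$$\|(F_P(X-E')F_P)^{-1}\|\le Cn^{1/5}/\epsilon.$$
By (6.3), the matrices $X-E'$ and $X-E'-(\Sigma-\delta\varsigma)=PHP-E'-\Sigma$ therefore have the same number of negative eigenvalues.

The second matrix is the Schur complement of $Q(H-E')Q$ in $H-E'$. By additivity of inertia, counting with multiplicity,
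$$\#\{\operatorname{spec}H<E'\}=\#\{\operatorname{spec}X<E'\}+\#\{\operatorname{spec}H^0<E-a\}.\tag{6.4}$$
By Step 2, the limiting probability that $\operatorname{dist}(E',\operatorname{spec}X)<\epsilon/N$ is $O(\epsilon)$. Since $\epsilon$ is arbitrary, (6.4) holds with probability $1-o(1)$ for each fixed $u$.

The last term of (6.4) does not depend on $u$. So, with probability tending to one, the rescaled spectra of $H$ and $X$ have the same number of points in each of any finitely many fixed intervals. Together with Step 2, this proves Theorem 1. ∎
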